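\documentclass{article}

\usepackage{amsfonts,amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\paragraph*{Proof}}{\par\medskip}
\newcommand\qed{\hfill$\square$}

\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\OO{{\mathcal O}}
\newcommand\TT{{\mathcal T}}
\newcommand\WW{{\mathcal W}}
\newcommand\be{{\mathbf e}}
\newcommand\eps\varepsilon
\newcommand\gal{{\mathrm{Gal}}}
\newcommand\ord{{\mathrm{ord}}}
\newcommand\covol{{\mathrm{covol}}}
\newcommand\height{{\mathrm h}}
\newcommand\im{{\mathrm{Im}\,}}
\newcommand\tO{{\widetilde O}}

\title{Rational Points on Atkin--Lehner Quotients\\ with More Than One Cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

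\begin{document}

\maketitle

\begin{abstract}
We prove that for every large non-squarefree~$N$ the rational points of
$X_0^*(N)$ are cusps or CM points. This is the non-squarefree case of a
conjecture of Elkies. The same holds for every Atkin--Lehner quotient of large
level with more than one cusp, for instance for $X_0^+(N)$ with~$N$ composite.
As an application we settle the Borel and split Cartan cases of Serre's
uniformity question for $\Q$-curves, with a bound independent of the field of
definition.

\bigskip

AMS 2020 Mathematics Subject Classification 11G18 (primary), 11G05, 11G16,
11J86 (secondary).
\end{abstract}

\section{Introduction}

Let~$N$ be a positive integer. To every divisor~$Q$ of~$N$ coprime to $N/Q$
corresponds an Atkin--Lehner involution~$w_Q$ of the modular curve $X_0(N)$.
These involutions are defined over~$\Q$ and form a group $\WW(N)$. For a
subgroup~$W$ of $\WW(N)$ we consider the quotient $X_0(N)/W$. It is denoted by
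$X_0^+(N)$ when~$W$ is generated by~$w_N$, and by $X_0^*(N)$ when $W=\WW(N)$.
A rational point of such a curve is called \textsl{trivial} if it is a cusp or
comes from an elliptic curve with complex multiplication (CM). The other
rational points come from non-CM \textsl{$\Q$-curves}, that is, elliptic curves
over~$\bar\Q$ isogenous to all their conjugates. Elkies~\cite{Elk04}
conjectured that
\begin{quotation}\noindent\textsl{for all sufficiently large~$N$, every
rational point of $X_0^*(N)$ is trivial.}\end{quotation}
Our first result proves this for the non-squarefree levels.

\begin{theorem}
\label{tstar}
There is an absolute effective constant~$N_0$ such that, for every
non-squarefree $N>N_0$, all rational points of $X_0^*(N)$ are trivial.
\end{theorem}

This is a case of a more general statement. The curve $X_0(N)/W$ has a single
cusp exactly when~$N$ is squarefree and $W=\WW(N)$. We treat all the other
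quotients.

\begin{theorem}
\label{tmain}
There is an absolute effective constant~$N_0$ with the following property. Let
$N>N_0$, and let~$W$ be a subgroup of $\WW(N)$ such that $X_0(N)/W$ has more
than one cusp. Then all rational points of $X_0(N)/W$ are trivial. In
particular, this holds for $X_0^+(N)$ for every composite $N>N_0$.
\end{theorem}

We do not compute~$N_0$. The curves with one cusp, such as $X_0^+(p)$ with~$p$
prime, are beyond the method, and Elkies' conjecture remains open for them.

For $W=1$ Theorem~\ref{tmain} is due to Mazur~\cite{Ma78}. For prime
powers~$N$ it is due to Bilu, Parent and Rebolledo~\cite{BP11,BPR13}, who build
on Momose~\cite{Mo86}. Momose~\cite{Mo87} and Arai--Momose~\cite{AM10} treated
$X_0^+(N)$ for composite~$N$ with a prime factor~$p$ of a special kind; one of
the conditions in~\cite{Mo87} is that the whole minus part of $J_0(p)$ has
rank~$0$. The closest work is that of Hashimoto, Keller and Le
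Fourn~\cite{HKL25}. For non-squarefree~$N$ with $X_0^*(N)$ of positive genus,
apart from three levels, they show that $(2^2\cdot61^2)^Nj$ is an algebraic
integer at every non-cuspidal rational point. They propose to reach the
non-squarefree case of the conjecture by Runge's method; in~\cite{ADK26} this
step is described as work in progress.

We follow the plan introduced by Bilu and Parent~\cite{BP08}. One shows
that~$j$ is integral, bounds its height from above by Runge's method applied to
a modular unit, and bounds it from below by an isogeny estimate. Two obstacles
appear here. First, a denominator as large as~$2^N$ is fatal for Runge's
method, so that we need exact integrality at~$2$ as well. We obtain it in
Section~\ref{sint} by controlling one Hecke eigenvalue of a quotient of
rank~$0$.

The second obstacle is more serious. If the square part of~$N$ is small, the
upper and the lower bound are both $N^{1/2+o(1)}$, and they do not contradict
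each other. We use their near equality to locate the point. In
Section~\ref{scusps} we show that exactly two cusps are close to it, and that
complex conjugation fixes both. This is impossible if an odd square~$>1$
divides the level. In the remaining cases we find, in Section~\ref{scm}, a CM
point very close to our point, and the Runge unit measures the distance between
the two. The arithmetic of this unit (Section~\ref{sunit}), together with a
linear form in two logarithms (Section~\ref{sproof}), then yields a
contradiction. The last step is in the spirit of Baker's treatment of the class
number problems \cite[Chapter~5]{Ba75}.

In Section~\ref{sthm} we deduce Theorem~\ref{tmain} and give an application to
Galois representations. Let~$E$ be a non-CM $\Q$-curve. For
$\sigma\in\gal(\bar\Q/\Q)$ let $\mu_\sigma\colon\sigma E\to E$ be the cyclic
isogeny, which is unique up to sign, and let $d(E)$ be the least common multiple
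of the degrees of the~$\mu_\sigma$. For a prime $p\nmid d(E)$ the map
$\sigma\mapsto\mu_\sigma\circ\sigma$ is a projective representation
$$
\bar\rho_{E,p}\colon\gal(\bar\Q/\Q)\to\mathrm{PGL}(E[p]).
$$

\begin{theorem}
\label{tq}
There is an absolute effective constant~$q_0$ such that, for every non-CM
$\Q$-curve~$E$ and every prime $p>q_0$ not dividing $d(E)$, the image
of~$\bar\rho_{E,p}$ is contained neither in a Borel subgroup nor in the
normalizer of a split Cartan subgroup.
\end{theorem}

For curves over~$\Q$ this is proved in~\cite{Ma78,BP11}. For $\Q$-curves over
imaginary quadratic fields it is due to Le Fourn~\cite{LF16}, after
Ellenberg~\cite{Ell04}. In Theorem~\ref{tq} neither the field of definition nor
its degree is restricted.

\subsection{Notation, conventions}

We view~$\bar\Q$ inside~$\C$ and put $G_\Q=\gal(\bar\Q/\Q)$. The letters
$\ell,p,q,r$ denote primes, and $\omega(N)$ is the number of prime factors
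of~$N$. We write $\height(\cdot)$ for the absolute logarithmic height and
$\height_F(\cdot)$ for the stable Faltings height. For a character~$\eta$ of
$\WW(N)$ we abbreviate $\eta(w_Q)$ to $\eta(Q)$. Newforms have weight~$2$ and
trivial character.

All implied constants are effective. We write $X\lesssim X'$ if
$X\le c(\gamma)N^\gamma X'$ for every $\gamma>0$, with an effective $c(\gamma)$
depending on~$\gamma$ only. We write $X\approx X'$ if
$X\lesssim X'\lesssim X$, and $\tO(X)$ for a quantity of absolute value
$\lesssim X$. The estimate $2^{\omega(N)}\lesssim1$ is used throughout.

\section{Isogeny Trees}
\label{stree}

\subsection{The Galois Action}

We use the language of Elkies~\cite{Elk04}. Let~$E$ be a non-CM $\Q$-curve.
Write $E(\C)=\C/\Lambda$ and put $V=\Q\Lambda\subset\C$. Since~$E$ has no CM,
only rational numbers multiply~$V$ into itself. Hence the set~$\TT$ of
isomorphism classes of curves isogenous to~$E$ is the set of lattices in~$V$
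modulo~$\Q^\times$. It is the restricted product of the vertex sets of the
Bruhat--Tits trees~$\TT_\ell$ of $V\otimes\Q_\ell$. We call the elements
$x=(x_\ell)$ of~$\TT$ \textsl{vertices} as well, and we write $E_x$, $j_x$
and~$\Lambda_x$ for the corresponding curve, its invariant and a lattice.

There is a cyclic isogeny $E_x\to E_{x'}$, unique up to sign. Its degree is
$$
\deg(x,x')=\prod_\ell\ell^{\,\mathrm{dist}(x_\ell,x'_\ell)},
$$
and every other isogeny $E_x\to E_{x'}$ has larger degree. Thus a pair $(x,x')$
of degree~$n$ is a point of $X_0(n)$. The group~$G_\Q$ acts on~$\TT$ and
preserves degrees. As $x_\ell=x'_\ell$ means $\ell\nmid\deg(x,x')$, this action
comes from an action by automorphisms on each tree~$\TT_\ell$.

\subsection{Boxes}
\label{ssbox}

A \textsl{box of level~$N$} is a $G_\Q$-stable subset $B=\prod B_\ell$ of~$\TT$,
where~$B_\ell$ is a path without backtracking whose length is the exponent
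of~$\ell$ in~$N$. We let~$w_Q$ act on~$B$ by reversing the paths~$B_\ell$ with
$\ell\mid Q$. On pairs of opposite corners of~$B$ this is the usual action on
$X_0(N)$. Every $\sigma\in G_\Q$ acts on~$B$ as some~$w_Q$. So the~$j_x$ with
$x\in B$ generate a field~$K$ which is a compositum of quadratic fields, and
$[K:\Q]\le2^{\omega(N)}$.

Let $(x,x')\in X_0(N)$ lie above a non-trivial rational point of $X_0(N)/W$. The
paths joining~$x_\ell$ to~$x'_\ell$ then form a box of level~$N$ on which~$G_\Q$
acts through~$W$.

We single out three types of boxes.
\begin{itemize}
\item[I.] The level~$N$ is squarefree, and~$G_\Q$ acts through the kernel of a
non-trivial character~$\eps$ of $\WW(N)$. We denote by~$T$ the non-empty set of
primes $\ell\mid N$ with $\eps(\ell)=-1$.
\item[II.] $N=p^kM$, where~$p$ is odd, $k\in\{2,3\}$, and~$M$ is squarefree and
prime to~$p$.
\item[III.] $N=8M$, where~$M$ is odd and squarefree. Here we put $p=2$ and
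$k=3$.
\end{itemize}
All the theorems will be deduced from the following statement.

\begin{proposition}
\label{pmain}
There is an absolute effective constant $q_0\ge3$ such that the level of a box
of type I, II or III has no prime factor exceeding~$q_0$.
\end{proposition}

In Sections~\ref{sint}--\ref{sproof} we fix a box~$B$ of one of these types and
a prime factor~$q$ of its level~$N$. We assume that~$q$, and therefore~$N$,
exceeds a suitable effective constant, and we look for a contradiction. The
following notation will be used there.

In type~I we choose $p\in T$, taking $p=q$ if $q\in T$. We fix $x^0\in B$ and
put $\eps(w_Qx^0)=\eps(Q)$; this is a $G_\Q$-invariant function on~$B$. We also
put $C=B$ and $\varpi=1$.

In types II and III we denote the successive vertices of~$B_p$ by
$z_0,\dots,z_k$. We let~$C$ be the box obtained by deleting~$z_0$ and~$z_k$
from~$B_p$, and we put $\varpi=p$.

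In all cases we call~$C$ the \textsl{core}. Its level $N/\varpi^2$ is
squarefree, so that each~$C_\ell$ is a vertex or an edge.

\subsection{The Isogeny Estimate}

We use the theorem of Masser and W\"ustholz~\cite{MW90} in the form given by
Gaudron and R\'emond \cite[Th\'eor\`eme~1.4]{GR14}.

\begin{proposition}
\label{pgr}
Let $E_1,E_2$ be elliptic curves over a number field of degree~$d$, isogenous
over~$\bar\Q$. Then they are linked by an isogeny over~$\bar\Q$ of degree at most
$10^{13}d^2\max\{\height_F(E_1),\log d,1\}^2$.
\end{proposition}

\begin{corollary}
\label{cgr}
If~$x$ is a vertex of any box of sufficiently large level~$N$, then
$\height(j_x)\gtrsim N^{1/2}$.
\end{corollary}

\begin{proof}
Let $x',x''$ be opposite corners of the box. The two curves have models
over~$K$, and every isogeny between them has degree at least~$N$. Hence
$\height_F(E_{x'})\gtrsim N^{1/2}$. On the other hand, $\deg(x,x')\le N$, and
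the standard height inequalities~\cite{Fa83,Si86} give
$$
\height_F(E_{x'})\le\height_F(E_x)+\tfrac12\log N
\le\tfrac1{12}\height(j_x)+\tfrac12\log N+O(1).
$$
The result follows.\qed
\end{proof}

\section{Integrality of the $j$-Invariant}
\label{sint}

\begin{proposition}
\label{pint}
The number~$j_x$ is an algebraic integer for every $x\in\TT$.
\end{proposition}

The proof is a form of Mazur's method~\cite{Ma78}. For non-squarefree levels
this method was developed in~\cite{Mo86,HKL25}, and quotients of rank~$0$ of
$J_0(pq)$ were used for this purpose in~\cite{HKL25}. What we add is the
treatment of the places above~$2$.

\subsection{A Quotient of Rank Zero}

\begin{lemma}
\label{lnew}
Let~$\ell$ be a prime and~$\Sigma$ a finite set of real algebraic numbers.
Let~$D$ be prime to~$\ell$ and larger than an effective constant depending
on~$\ell$ and~$\Sigma$. Let~$\eta$ be a character of $\WW(D)$ with $\eta(D)=-1$.
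Then there is a newform~$f$ of some level $D'\mid D$ with $L(f,1)\ne0$ and
$a_\ell(f)\notin\Sigma$. If~$D$ is squarefree, then moreover $f|w_r=\eta(r)f$
for all primes $r\mid D'$.
\end{lemma}

\begin{proof}
Let~$F$ run through an orthonormal basis of the $\eta$-eigenspace of
$S_2(\Gamma_0(D))$, consisting of eigenforms for the Hecke operators of index
prime to~$D$. The Petersson formula for this eigenspace \cite[Section~5]{LF17}
reads
$$
\frac{2^{\omega(D)}}{4\pi\sqrt{mn}}\sum_F\overline{a_m(F)}a_n(F)
=\delta_{mn}-2\pi\sum_Q\eta(Q)\sum_c
\frac{S(m,nQ^{-1};c)}{c\sqrt Q}\,J_1\!\left(\frac{4\pi\sqrt{mn}}{c\sqrt Q}\right).
$$
Here~$Q$ runs through the divisors of~$D$ prime to $D/Q$, and~$c$ through the
positive multiples of $D/Q$ prime to~$Q$. By Weil's bound for Kloosterman sums
and the inequality $|J_1(u)|\le|u|/2$, the inner sum is
$$
\ll_m\frac{\sqrt n}Q\sum_cc^{-5/4}\ll\frac{\sqrt n}D.
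$$
Since $F|w_D=-F$, we have $L(F,1)=2\sum_na_n(F)n^{-1}e^{-2\pi n/\sqrt D}$.
Multiplying the formula by $\sqrt{m/n}\,e^{-2\pi n/\sqrt D}$ and summing
over~$n$, we find
\begin{equation}
\label{emoment}
\frac{2^{\omega(D)}}{8\pi}\sum_F\overline{a_m(F)}L(F,1)
=1+O_m\bigl(2^{\omega(D)}D^{-1/2}\bigr).
\end{equation}

Let~$\lambda_F$ be the eigenvalue of~$T_\ell$ on~$F$. Then
$a_{\ell^i}(F)=P_i(\lambda_F)a_1(F)$, where the polynomial~$P_i$ is defined by
$P_i(2\sqrt\ell\cos\theta)=\ell^{i/2}\sin((i+1)\theta)/\sin\theta$. Each
$P_i(2\sqrt\ell\cos\theta)$ has integral~$1$ against the positive measure
$$
d\mu=\frac2\pi\,\frac{\sin^2\theta\,d\theta}{1-2\ell^{-1/2}\cos\theta+\ell^{-1}}
\qquad(0\le\theta\le\pi).
$$
Put $R(X)=\prod_{a\in\Sigma}(X-a)^2$ and expand~$R$ in the basis $(P_i)$.
Then~(\ref{emoment}) shows that, as $D\to\infty$,
$$
\frac{2^{\omega(D)}}{8\pi}\sum_F\overline{a_1(F)}L(F,1)R(\lambda_F)
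\longrightarrow\int R(2\sqrt\ell\cos\theta)\,d\mu>0,
$$
with an effective rate. So some~$F$ has $L(F,1)\ne0$ and
$\lambda_F\notin\Sigma$. This~$F$ is a combination of forms $f(d\tau)$, for a
newform~$f$ of level $D'\mid D$. We have $a_\ell(f)=\lambda_F$, and $L(F,1)$ is
a multiple of $L(f,1)$. If~$D$ is squarefree and $r\mid D'$, then~$w_r$ acts on
all these $f(d\tau)$ by the same sign as on~$f$~\cite{AL70}.\qed
\end{proof}

If $L(f,1)\ne0$, then the quotient~$A_f$ of $J_0(D')$ attached to~$f$ has only
finitely many rational points, by the theorem of Kolyvagin and
Logachev~\cite{KL90}; see also \cite[Corollary~14.3]{Ka04}.

Let~$\Sigma$ consist of the numbers $1+2\xi$ and $n+4\xi$, where
$n\in\{-1,0,1,2\}$ and~$\xi$ is an algebraic integer with all its conjugates in
$[-1.95,1.95]$. By Kronecker's theorem such a~$\xi$ is of the form
$\zeta+\zeta^{-1}$ with~$\zeta$ a root of unity of bounded order. Hence~$\Sigma$
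is finite.

We apply Lemma~\ref{lnew} with $D=\mathrm{lcm}(p,q)$ and $\eta(p)=-1$, putting
$\eta(q)=1$ if $q\ne p$. In type~I this~$\eta$ agrees with~$\eps$. We obtain a
newform~$f$ of level $D'\mid D$ such that $A_f(\Q)$ is finite and
\begin{equation}
\label{esigma}
a_2(f)\notin\Sigma\quad\text{if $p\ne2$},\qquad
a_3(f)\notin\Sigma\quad\text{if $p=2$}.
\end{equation}
Since $L(f,1)\ne0$, we have $\eta(D')=-1$, that is, $p\mid D'$. Let
$\phi\colon X_0(D')\to A_f$ be the natural map with $\phi(\infty)=0$. For
$Q\mid D'$ the difference $\phi\circ w_Q-\eta(Q)\phi$ is a constant rational
point, hence a torsion point.

\subsection{A Relation Between Tate Parameters}

Assume that Proposition~\ref{pint} is false. Then there is an embedding
$\bar\Q\subset\bar\Q_\ell$ for which all the~$E_x$ are Tate curves. Let~$v$ be
the valuation with $v(\ell)=1$, and let $t(x)\in\bar\Q_\ell$ be the Tate
parameter of~$E_x$. Thus $v(t(x))>0$, and $t(\sigma x)=\sigma t(x)$ for~$\sigma$
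in the decomposition group.

For a prime~$r$, one of the $r+1$ vertices~$x'$ with $\deg(x,x')=r$ has
parameter $t(x)^r$. We say that it is \textsl{higher} than~$x$. The others are
\textsl{lower}; their parameters are the $r$-th roots of $t(x)$. This orients the
edges of~$\TT_r$, independently of the other components of~$x$, because
isogenies of degree prime to~$r$ respect the subgroup~$\mu_r$ of the Tate curve.
The decomposition group preserves the orientation. In particular, it fixes the
core pointwise.

Let $g=\sum a_ne^{2\pi in\tau}$ be any conjugate of~$f$, and put
$I_g(t)=\sum_{n\ge1}a_nt^n/n$. Let $\log_g\colon A_f(\bar\Q_\ell)\to\bar\Q_\ell$
be the logarithm attached to the invariant differential corresponding to~$g$. It
is a homomorphism, so it kills torsion. The Tate curve with its
subgroup~$\mu_{D'}$ identifies $\mathrm{Spf}\,\Z[[t]]$ with the completion of
the modular model of $X_0(D')$ along the cusp~$\infty$, which lies in the smooth
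locus \cite[Chapitre~VII]{DR73}. By the N\'eron property, $\phi$ maps this
completion to the formal group of~$A_f$. Therefore
$$
\log_g\phi\bigl(\bar\Q_\ell^\times/t^\Z,\mu_{D'}\bigr)=I_g(t)\qquad(v(t)>0).
$$
Now let $\deg(x,x')=D'$, and let~$x''$ be the vertex whose $r$-component is the
lower of $x_r,x'_r$ for every~$r$. Applying~$w_Q$ with $Q=\deg(x,x'')$, we get
\begin{equation}
\label{elog}
\log_g\phi(x,x')=\eta\bigl(\deg(x,x'')\bigr)\,I_g\bigl(t(x'')\bigr).
\end{equation}

\begin{lemma}
\label{lrel}
There are $b_1,b_2,\ldots\in\Q_\ell$ and a positive integer~$m$ such that
\begin{equation}
\label{erel}
\sum_{n\ge1}\frac{a_n(g)\,b_n}n=0
\end{equation}
for every conjugate~$g$ of~$f$. Moreover $v(b_n)\ge nm$, with equality for
$n=1,2$, and with equality for all~$n$ if $p=2$.
\end{lemma}

\begin{proof}
In type~I the point $\sum_{x\in B}\eps(x)\phi(x,w_{D'}x)$ is rational, hence
torsion. Let $t\in\Q_\ell$ be the parameter of the lowest vertex of~$B$.
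Since~$\eta$ agrees with~$\eps$, formula~(\ref{elog}) gives
\begin{equation}
\label{erel1}
\sum_{d\mid N/D'}\eps(d)I_g(t^d)=0.
\end{equation}

In types II and III consider $\sum\phi(x,x')$, the sum being over $x\in C$ and
$x'\in B\setminus C$ with $\deg(x,x')=D'$. This point is again rational, hence
torsion. Let~$t_i$ be the parameter of the vertex of~$B$ whose $p$-component
is~$z_i$ and whose other components are as low as possible. A vertex of~$\TT_p$
has only one higher neighbour, so that $v(t_i)$ is minimal at an endpoint
of~$B_p$. We may assume that this is~$z_0$, and we put $t=t_0$. Let~$t'$ be the
one of $t_{k-1},t_k$ with the smaller valuation. Then~(\ref{elog}) gives
\begin{equation}
\label{erel2}
\sum_{d\mid M,\ (d,D')=1}\bigl(I_g(t^d)\pm I_g(t'^d)\bigr)=0,
\end{equation}
where the sign is~$+$ if $t'=t_k$.

There are two possibilities. Suppose first that $k=2$ and that both~$z_0$
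and~$z_2$ are lower than~$z_1$. Then~$p$ is odd, and $t'=t_2=\zeta t$ for a
primitive $p$-th root of unity~$\zeta$. The set $\{t,t'\}$ is stable under the
decomposition group. In all other cases both $v(t')$ and $v(t_k)$ are at least
$p\,v(t)$. Then the decomposition group cannot reverse~$B_p$, and
$t,t'\in\Q_\ell$.

Expanding~(\ref{erel1}) or~(\ref{erel2}), we obtain~(\ref{erel}) with
$b_n\in\Q_\ell$ independent of~$g$. Modulo~$t^{2n}$ we have
$b_n\equiv(1+\zeta^n)t^n$ in the case involving~$\zeta$, and $b_n\equiv t^n$
otherwise. As~$p$ is odd in the former case, $1+\zeta$ and $1+\zeta^2$ are
units. So we may take $m=v(t)=v(b_1)$.\qed
\end{proof}

\subsection{Proof of Proposition~\ref{pint}}

The~$a_n(g)$ are algebraic integers and $a_1(g)=1$. If $\ell\ge3$ or $m\ge2$,
then $nm-v(n)>m$ for all $n\ge2$. The first term of~(\ref{erel}) then has
smaller valuation than all the others, which is impossible. Thus $\ell=2$ and
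$m=1$.

Assume that $p\ne2$. The terms with $n\ge3$ are divisible by~$4$, while $b_1/2$
and $b_2/4$ are units of~$\Z_2$. Hence $a_2(g)\equiv1\bmod2$. This holds for
every conjugate~$g$, so that $\xi=(a_2(f)-1)/2$ is an algebraic integer. Its
conjugates are real and bounded by $(2\sqrt2+1)/2<1.95$, which
contradicts~(\ref{esigma}).

Assume that $p=2$. Then~$2$ divides~$D'$ exactly, and $f|w_2=-f$. So
$a_{2^in}(g)=a_n(g)$ for all~$i$ and~$n$. Relation~(\ref{erel}) becomes
$$
\sum_{n\text{ odd}}a_n(g)\,b'_n=0,\qquad
b'_n=\sum_{i\ge0}\frac{b_{2^in}}{2^in}\in\Q_2.
$$
Here $v(b'_3)=3$, and $v(b'_n)\ge5$ for $n\ge5$. Hence
$a_3(g)\equiv-b'_1/b'_3\bmod4$ for every~$g$. The right-hand side lies
in~$\Z_2$ and does not depend on~$g$. So $\xi=(a_3(f)-n)/4$ is an algebraic
integer for some $n\in\{-1,0,1,2\}$. Its conjugates are real and bounded by
$(2\sqrt3+2)/4<1.95$, which again contradicts~(\ref{esigma}).\qed

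\section{The Runge Unit}
\label{sunit}

\subsection{Construction}

For a lattice $\Lambda\subset\C$ put
$\delta(\Lambda)=\Delta(\Lambda)\,\covol(\Lambda)^6$, where~$\Delta$ is the
discriminant form. This is invariant under real homotheties, so that
$\delta(x)=\delta(\Lambda_x)$ is well defined for $x\in\TT$. Put
$$
u(x,x')=\delta(x')/\delta(x).
$$
If $\deg(x,x')=n$, this is the value at $(x,x')$ of the modular unit
$n^6\Delta(n\tau)/\Delta(\tau)$ on $X_0(n)$, which is defined over~$\Q$. Hence
$\sigma u(x,x')=u(\sigma x,\sigma x')$. The functions
$n^{12}\Delta(n\tau)/\Delta(\tau)$ and $\Delta(\tau)/\Delta(n\tau)$ are integral
over $\Z[j]$, see \cite[Chapter~12]{La73}. By Proposition~\ref{pint},
\begin{equation}
\label{eunit}
n^6u(x,x')\quad\text{and}\quad n^6u(x,x')^{-1}\quad
\text{are algebraic integers.}
\end{equation}

We define a finitely supported $G_\Q$-invariant function $\nu\colon\TT\to\Z$ of
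total mass~$0$. In type~I it is~$\eps$ on~$B$ and~$0$ elsewhere. In types II and
III it is $\nu_p(x_p)$ if $x_\ell\in B_\ell$ for all $\ell\ne p$, and~$0$
otherwise, where
$$
\nu_p=[z_0]+[z_k]-[z_1]-[z_{k-1}]\quad\text{(type II)},\qquad
\nu_2=[z_0]+[z_3]-[z_0']-[z_3']\quad\text{(type III)}.
$$
Here $[z]$ is the indicator function of~$z$, and $z_0',z_3'$ are the neighbours
of $z_1,z_2$, respectively, which do not lie on~$B_2$. In all cases
$\sum_x|\nu(x)|\le2^{\omega(N)+1}$. We put
$$
U=\prod_x\delta(x)^{\nu(x)}.
$$

\begin{proposition}
\label{punit}
The number~$U$ is, up to sign, a power of~$p$ with integer exponent, and
$\log|U|=\tO(1)$. In type~I with $|T|\ge2$ we have $U=\pm1$.
\end{proposition}

\begin{proof}
In type~I we have $U=\prod_{\eps(x)=1}u(w_rx,x)$ for every $r\in T$. In type~II
we pair~$z_1$ with~$z_0$ and~$z_{k-1}$ with~$z_k$. In type~III we pair~$z_0'$
with~$z_0$ and~$z_3'$ with~$z_3$. In each case~$U$ is the product of the
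$u(x,x')$ over a $G_\Q$-stable set of at most $2^{\omega(N)}$ pairs of degree
$p$ or~$p^2$. So~$U$ is rational, and~(\ref{eunit}) gives the first two
assertions. In type~I the number $|U|$ is a power of every $r\in T$, which gives
the last one.\qed
\end{proof}

\subsection{The Isogeny Character}

When~$T$ consists of one large prime, we can still determine~$U$. The argument
is adapted from Mazur \cite[Sections~5--7]{Ma78}.

\begin{proposition}
\label{pchar}
There is an absolute effective constant~$p_0$ such that $U=\pm1$ whenever~$B$ is
of type~I with $T=\{p\}$ and $p>p_0$.
\end{proposition}

\begin{proof}
Let $x\in B$ and $x'=w_px$. It suffices to show that $u(x,x')$ is a unit at
every place above~$p$. We assume $p>3$. Take for~$E$ a model of~$E_x$ over~$K$,
and let~$H$ be the kernel of $E_x\to E_{x'}$. Let~$\lambda$ be the character of
$\gal(\bar\Q/K)$ on~$H$, and~$\chi$ the cyclotomic character modulo~$p$.

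The group~$G_\Q$ fixes~$x_p$ and~$x'_p$. So $p\nmid d(E)$, and~$\bar\rho_{E,p}$
stabilizes~$H$. Dividing the eigenvalue on~$H$ by the eigenvalue on $E[p]/H$, we
get a character $\psi\colon G_\Q\to\F_p^\times$. Its restriction to
$\gal(\bar\Q/K)$ is $\lambda^2\chi^{-1}$.

For a place~$v$ above a prime~$\ell$ put $F_v=K_v(E[12])$. Since~$j_x$ is
integral, $E$ has good reduction over~$F_v$~\cite{ST68}. As~$K$ is a compositum
of quadratic fields, $[K_v:\Q_\ell]\le8$. Hence $[F_v:\Q_\ell]$ is bounded by an
absolute constant; let~$A$ be its factorial. Then~$\psi^A$ is unramified at every
$\ell\ne p$.

Fix $v\mid p$. Let~$\OO$ be the ring of integers of the maximal unramified
extension of~$F_v$, let~$v$ be its normalized valuation, and put $e=v(p)$.
By~\cite{TO70,Ra74}, the closure of~$H$ in the N\'eron model is
$\mathrm{Spec}\,\OO[X]/(X^p-aX)$, with $0\le s=v(a)\le e$. On the inertia group
of~$F_v$ we have $\lambda=\theta^s$ and $\chi=\theta^e$, where~$\theta$ is the
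fundamental character of level~$1$. The cotangent space of this group scheme is
$\OO/a\OO$. So the isogeny pulls a N\'eron differential of $E/H$ back to~$a$
times a N\'eron differential of~$E$. It follows that
\begin{equation}
\label{eval}
v\bigl(u(x,x')\bigr)=v(p^{-6}a^{12})=6(2s-e).
\end{equation}

The character $\psi^e\chi^{e-2s}$ is trivial on the inertia group of~$F_v$. Its
$A$-th power is therefore unramified at all primes, and hence trivial. Thus
$\lambda^{2eA}=\chi^{2sA}$ on $\gal(\bar\Q/K)$. We evaluate this at a Frobenius
element of~$F_{v'}$, where $v'\mid3$. Let~$3^n$ be the order of the residue
field. One of the two Frobenius eigenvalues~$\alpha$ of the reduction of~$E$
satisfies
$$
\alpha^{2eA}\equiv3^{2snA}
$$
modulo a prime above~$p$. The difference of the two sides is an algebraic
integer of degree at most~$2$ whose conjugates are absolutely bounded. So it
vanishes if~$p$ exceeds an absolute constant. Since $|\alpha|=3^{n/2}$, we get
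$e=2s$, and~(\ref{eval}) completes the proof.\qed
\end{proof}

\section{The Two Nearest Cusps}
\label{scusps}

\subsection{Nearness to a Cusp}

By a \textsl{cusp} we now mean a line~$\kappa$ in the $\Q$-vector space~$V$. For
$x\in\TT$ write $\Lambda_x\cap\kappa=\Z\be$ and $\Lambda_x=\be(\Z+\Z\tau)$ with
$\im\tau>0$. Put
$$
y_\kappa(x)=\im\tau=\frac{\covol(\Lambda_x)}{|\be|^2},\qquad
y(x)=\max_\kappa y_\kappa(x)\ge\frac{\sqrt3}2.
$$
If two distinct cusps $\kappa,\kappa'$ meet at an angle~$\theta$, then
\begin{equation}
\label{etwo}
y_\kappa(x)\,y_{\kappa'}(x)=\frac{\sin^2\theta}{m^2}\le1,\qquad
m=[\Lambda_x:(\Lambda_x\cap\kappa)+(\Lambda_x\cap\kappa')].
\end{equation}
A cusp~$\kappa$ determines an end of each tree~$\TT_\ell$. Moving~$x_\ell$ one
step towards this end multiplies $y_\kappa(x)$ by~$\ell$. Any other step divides
it by~$\ell$.

Put $\Phi(\Lambda)=-\log|\delta(\Lambda)|$, which is invariant under all complex
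homotheties, and $\Phi(x)=\Phi(\Lambda_x)$. With~$\tau$ as above, the product
expansion of~$\Delta$ gives
\begin{equation}
\label{ephi}
\Phi(x)=2\pi\,\im\tau-6\log\im\tau-12\log2\pi
-24\sum_{n\ge1}\log\bigl|1-e^{2\pi in\tau}\bigr|.
\end{equation}
In particular $\Phi(x)=2\pi y(x)+O\bigl(\log(2+y(x))\bigr)$. We also have
$\log|j_x|\le2\pi y(x)+O(1)$.

Let~$x_\kappa$ be the vertex of the core~$C$ at which~$y_\kappa$ is maximal, and
put $Y_\kappa=y_\kappa(x_\kappa)$. Each component of~$x_\kappa$ is the vertex
of~$C_\ell$ closest to the end~$\kappa$, and
\begin{equation}
\label{ecore}
y_\kappa(x)=Y_\kappa/\deg(x,x_\kappa)\qquad(x\in C).
\end{equation}
On the support of~$\nu$ we have $y_\kappa(x)\le\varpi Y_\kappa$. We number the
cusps $\kappa_1,\kappa_2,\dots$ so that the numbers $Y_i=Y_{\kappa_i}$ do not
increase, and we put $x_i=x_{\kappa_i}$.

\begin{lemma}
\label{lthree}
We have $Y_1Y_2\le N/\varpi^2$ and $Y_1Y_2Y_3\le N/\varpi^2$.
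\end{lemma}

\begin{proof}
By~(\ref{etwo}) and~(\ref{ecore}), $Y_iY_j\le\deg(x_i,x_j)$ for $i\ne j$. This
degree divides the level $N/\varpi^2$ of~$C$, which gives the first inequality.
Each prime factor of this level divides at most two of the three degrees with
$1\le i<j\le3$, because an edge has only two vertices. Multiplying the three
inequalities gives the second one.\qed
\end{proof}

The following number plays the role of the order of the Runge unit at~$\kappa$:
$$
\ord(\kappa)=\frac1{Y_\kappa}\sum_x\nu(x)\,y_\kappa(x).
$$
In type~I, formula~(\ref{ecore}) gives
\begin{equation}
\label{eord}
\ord(\kappa)=\eps(x_\kappa)\prod_{\ell\mid N}
\left(1+\frac{\eps(\ell)}\ell\right).
\end{equation}
In types II and III we call~$\kappa$ \textsl{extreme} if the ray from~$C_p$ to
the end~$\kappa$ passes through~$z_0$ or~$z_k$. Then $\ord(\kappa)$ is
$\prod_{\ell\mid M}(1+1/\ell)$ times the entry of the following table.
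$$
\begin{array}{l|ccc}
&\text{II, }k=2&\text{II, }k=3&\text{III}\\ \hline
\kappa\text{ extreme}&p+p^{-1}-2&(p-1)(1-p^{-2})&3/2\\
\kappa\text{ not extreme}&2p^{-1}-2&p^{-2}-1&-3/2
\end{array}
$$
So in these types $\ord(\kappa)$ is positive exactly when~$\kappa$ is extreme.
In all types $|\ord(\kappa)|\gtrsim1$. In types I and III the absolute value
$|\ord(\kappa)|$ does not depend on~$\kappa$, and it is $\approx1$.

\subsection{Comparing the Two Bounds}

\begin{proposition}
\label{pbal}
We have $\varpi\lesssim1$, $Y_1\approx Y_2\approx N^{1/2}$ and $Y_3\lesssim1$.
Moreover
\begin{equation}
\label{ebal}
\ord(\kappa_1)Y_1+\ord(\kappa_2)Y_2=\tO(1).
\end{equation}
In particular, $\ord(\kappa_1)$ and $\ord(\kappa_2)$ have opposite signs.
\end{proposition}

\begin{proof}
For $x\in C$ the number~$j_x$ is an algebraic integer, and its conjugates are
among the~$j_{x'}$ with $x'\in C$. Hence $\height(j_x)\le2\pi Y_1+O(1)$, and
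Corollary~\ref{cgr} gives
\begin{equation}
\label{elow}
Y_1\gtrsim N^{1/2}.
\end{equation}
Next, $\sum_x\nu(x)\Phi(x)=-\log|U|=\tO(1)$ by Proposition~\ref{punit}.
Therefore
\begin{equation}
\label{erunge}
\sum_x\nu(x)\,y(x)=\tO\bigl(\log(NY_1)\bigr).
\end{equation}
On the support of~$\nu$ we have $0\le y(x)-y_{\kappa_1}(x)\le\varpi Y_2$.
So~(\ref{erunge}) implies $Y_1\lesssim\varpi Y_2+\log(NY_1)$. By~(\ref{elow})
the logarithm is negligible, and $Y_1\lesssim\varpi Y_2$. With
Lemma~\ref{lthree} we obtain
$$
N\lesssim Y_1^2\lesssim\varpi Y_1Y_2\le N/\varpi.
$$
This proves the estimates for $\varpi$, $Y_1$ and~$Y_2$. The second inequality
of the lemma then gives $Y_3\lesssim1$.

By~(\ref{etwo}), one of $y_{\kappa_1}(x)$ and $y_{\kappa_2}(x)$ is at most~$1$.
Hence $y(x)=y_{\kappa_1}(x)+y_{\kappa_2}(x)+O(1+\varpi Y_3)$ on the support
of~$\nu$. Inserting this in~(\ref{erunge}) gives~(\ref{ebal}). Both terms
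of~(\ref{ebal}) have absolute value $\gtrsim N^{1/2}$, so their signs
differ.\qed
\end{proof}

\subsection{Complex Conjugation}

The complex conjugate of~$E_x$ is $\C/\bar\Lambda_x$. As it is isogenous
to~$E_x$, there is $\alpha\in\C^\times$ with $\alpha\bar V=V$. Thus complex
conjugation acts on~$\TT$ through the $\Q$-linear map
$c\colon z\mapsto\alpha\bar z$ of~$V$. Let~$A_\ell$ be the line in~$\TT_\ell$
joining the ends~$\kappa_1$ and~$\kappa_2$.

\begin{proposition}
\label{pconj}
The cusps~$\kappa_1$ and~$\kappa_2$ are perpendicular, and~$c$ fixes the core
pointwise. The map~$c$ fixes every vertex of~$A_\ell$. For odd~$\ell$ it fixes
no other vertex of~$\TT_\ell$, and for $\ell=2$ its fixed vertices are at
distance at most~$1$ from~$A_2$. Finally, $B$ is not of type~II.
\end{proposition}

\begin{proof}
The map~$c$ is a similitude of~$\C$ preserving~$C$ and~$\nu$. Hence
$Y_{c\kappa}=Y_\kappa$ and $\ord(c\kappa)=\ord(\kappa)$. Since $Y_3<Y_2$, it
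preserves the set $\{\kappa_1,\kappa_2\}$. Since the two orders differ, it
preserves each of the two lines.

Now~$c$ is a multiple of a reflection. So these lines are perpendicular, and
after rescaling~$\alpha$ by a rational number we may assume that $c=1$
on~$\kappa_1$ and $c=-1$ on~$\kappa_2$. A vertex of~$\TT_\ell$ is fixed by~$c$
if and only if the corresponding $\Z_\ell$-lattices are stable. The vertices
of~$A_\ell$ correspond to the lattices which are the sum of their intersections
with the two eigenlines. In any lattice the quotient by this sum is cyclic, and
in a stable lattice it is killed by~$2$. This gives the description of the fixed
vertices.

An automorphism of a tree with a fixed vertex cannot reverse a path of odd
length. Hence~$c$ fixes~$C$ pointwise.

Suppose that~$B$ is of type~II, so that~$p$ is odd. If~$c$ fixes~$B_p$
pointwise, then $B_p\subset A_p$, and both cusps are extreme. Otherwise $k=2$
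and~$c$ exchanges~$z_0$ and~$z_2$. Then~$A_p$ contains~$z_1$ but neither~$z_0$
nor~$z_2$, and neither cusp is extreme. In both cases $\ord(\kappa_1)$ and
$\ord(\kappa_2)$ have the same sign, contrary to Proposition~\ref{pbal}.\qed
\end{proof}

\section{A Nearby CM Point}
\label{scm}

From now on~$B$ is of type I or III. Then $\ord(\kappa_2)=-\ord(\kappa_1)$,
and~(\ref{ebal}) gives
\begin{equation}
\label{eclose}
Y_1-Y_2=\tO(1).
\end{equation}
By~(\ref{etwo}), (\ref{ecore}) and Proposition~\ref{pconj}, we also have
\begin{equation}
\label{eprod}
Y_1Y_2=\deg(x_1,x_2)/m^2,\qquad m\in\{1,2\}.
\end{equation}

\subsection{An Involution Exchanging the Cusps}

\begin{lemma}
\label{liota}
There is a linear automorphism~$\iota$ of~$V$, of positive determinant, which
exchanges~$\kappa_1$ and~$\kappa_2$, preserves~$C$, and satisfies
$\nu(\iota x)=-\nu(x)$. It maps~$x_1$ to~$x_2$, and its action on~$C$ commutes
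with that of~$G_\Q$.
\end{lemma}

\begin{proof}
Choose non-zero $\be_i\in\kappa_i$. Identify~$A_\ell$ with~$\Z$ by attaching
to~$n$ the lattice $\Z_\ell\be_1+\ell^n\Z_\ell\be_2$. The projection of~$C_\ell$
to~$A_\ell$ is a vertex or an edge. Let $n_\ell/2$ be its midpoint; the
integer~$n_\ell$ is zero for almost all~$\ell$. Put $a=\prod\ell^{n_\ell}$ and
define $\iota\be_1=a\be_2$, $\iota\be_2=-\be_1$. Then~$\iota$ acts on~$A_\ell$
by $n\mapsto n_\ell-n$, so it preserves the projection of~$C_\ell$.

By Proposition~\ref{pconj}, either $C_\ell\subset A_\ell$, or $\ell=2$ and~$C_2$
contains a vertex at distance~$1$ from~$A_2$. In the second case the projection
of~$C_2$ is a single vertex. This vertex has only one neighbour outside~$A_2$,
so~$\iota$ fixes both. Thus $\iota C=C$. The action on~$C$ reverses some of the
edges~$C_\ell$, and therefore commutes with the Galois action. Since
$\iota\kappa_1=\kappa_2$, we have $\iota x_1=x_2$.

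In type~I the map~$\iota$ acts on~$B$ as some~$w_Q$. By~(\ref{eord}) we have
$\eps(x_2)=-\eps(x_1)$. Hence $\eps(Q)=-1$, and $\nu\circ\iota=-\nu$.

In type~III the map~$c$ cannot reverse~$B_2$. So it fixes $z_0,\dots,z_3$, and
hence also~$z_0'$ and~$z_3'$. A vertex outside~$A_2$ has a neighbour at distance
at least~$2$ from~$A_2$, which is not fixed. Therefore $z_1,z_2\in A_2$. Exactly
one of the two cusps is extreme, so that~$A_2$ continues either through~$z_0$
and~$z_3'$, or through~$z_0'$ and~$z_3$. In both cases~$\iota$ exchanges~$z_0$
with~$z_3'$, and~$z_0'$ with~$z_3$. Again $\nu\circ\iota=-\nu$.\qed
\end{proof}

\subsection{The Runge Unit as a Distance}

For real~$s$ let~$g_s$ be the $\R$-linear map of~$\C$ which multiplies the
line~$\R\kappa_1$ by~$e^{-s/2}$ and the line~$\R\kappa_2$ by~$e^{s/2}$. Put
$\Phi_s(x)=\Phi(g_s\Lambda_x)$.

The two lines are perpendicular, and~$\iota$ exchanges them and has positive
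determinant. Hence $\iota=\gamma g_{s_0}$ for some $s_0\in\R$ and some purely
imaginary~$\gamma$. (So the lattices $g_{s_0/2}\Lambda_x$ have CM.) It follows
that
\begin{equation}
\label{eshift}
\Phi(\iota x)=\Phi_{s_0}(x),\qquad
Y_2=y_{\iota\kappa_1}(\iota x_1)=e^{s_0}Y_1.
\end{equation}
In particular $|s_0|\approx N^{-1/2}|Y_1-Y_2|\lesssim N^{-1/2}$
by~(\ref{eclose}). Moreover $s_0\ne0$, since otherwise the non-real
number~$\gamma$ would multiply~$V$ into itself.

\begin{lemma}
\label{lder}
Let $|s|\le1$, and let~$x$ lie in~$C$ or in the support of~$\nu$. Then
$$
\frac d{ds}\Phi_s(x)
=2\pi\bigl(e^sy_{\kappa_1}(x)-e^{-s}y_{\kappa_2}(x)\bigr)+\tO(1).
$$
\end{lemma}

\begin{proof}
For a cusp~$\kappa$, take a basis $\be,\be\tau$ of~$\Lambda_x$ with
$\be\in\kappa$ and $\im\tau>0$, and put $\tau_\kappa(s)=g_s(\be\tau)/g_s(\be)$.
This point moves with hyperbolic speed~$1$. Its imaginary part is
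$e^sy_{\kappa_1}(x)$ for $\kappa=\kappa_1$, and $e^{-s}y_{\kappa_2}(x)$ for
$\kappa=\kappa_2$. For the other cusps it is $O(\varpi Y_3)=\tO(1)$.

Fix~$s$, and choose~$\kappa$ so that $\im\tau_\kappa(s)$ is maximal. On the
region $\im\tau\ge\sqrt3/2$ the right-hand side of~(\ref{ephi}) differs from
$2\pi\,\im\tau$ by a function with bounded hyperbolic gradient. Hence
$$
\frac d{ds}\Phi_s(x)=2\pi\frac d{ds}\im\tau_\kappa(s)+O(1).
$$
If~$\kappa$ is~$\kappa_1$ or~$\kappa_2$, this is the claim, because the term of
the other cusp is $O(1)$ by~(\ref{etwo}). Otherwise both sides of the claimed
formula are $\tO(1)$.\qed
\end{proof}

\begin{proposition}
\label{pdist}
We have $U\ne\pm1$ and $\bigl|\log|U|\bigr|\approx|Y_1-Y_2|$.
\end{proposition}

\begin{proof}
Put $\Psi(s)=\sum_x\nu(x)\Phi_s(x)$. Then $\Psi(0)=-\log|U|$. By~(\ref{eshift})
and Lemma~\ref{liota}, $\Psi(s_0)=-\Psi(0)$. Hence $2\log|U|=s_0\Psi'(s)$ for
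some~$s$ between~$0$ and~$s_0$. Lemma~\ref{lder} gives
$$
\Psi'(s)=2\pi\,\ord(\kappa_1)\bigl(e^sY_1+e^{-s}Y_2\bigr)+\tO(1),
$$
so that $|\Psi'(s)|\approx N^{1/2}$. Since $s_0\ne0$ and
$|s_0|\approx N^{-1/2}|Y_1-Y_2|$, both assertions follow.\qed
\end{proof}

\begin{proposition}
\label{psmall}
For $x\in C$ the number $u(x,\iota x)$ is real, and its degree and its height
are both $\lesssim1$.
\end{proposition}

\begin{proof}
This number lies in~$K$, and it is real because~$c$ fixes~$C$ pointwise.
Since~$\iota$ commutes with~$G_\Q$ on~$C$, its conjugates are of the form
$u(x',\iota x')$ with $x'\in C$. By~(\ref{eshift}) and Lemma~\ref{lder},
$$
\bigl|\log|u(x',\iota x')|\bigr|=|\Phi_{s_0}(x')-\Phi_0(x')|
\lesssim|s_0|N^{1/2}\lesssim1.
$$
Finally, $N^6u(x,\iota x)$ is an algebraic integer by~(\ref{eunit}).\qed
\end{proof}

\section{Proof of Proposition~\ref{pmain}}
\label{sproof}

We need the following special case of Baker's estimate \cite[Theorem~1]{Ba77}.

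\begin{proposition}
\label{pbaker}
There is an absolute effective constant~$c_0$ with the following property. Let
$\alpha>0$ and $\beta\ne0$ be real algebraic numbers whose degrees and heights
are at most~$H$, where $H\ge2$. Then $|\log\alpha-\pi\beta|\ge\exp(-H^{c_0})$.
\end{proposition}

Indeed, $\log\alpha-\pi\beta=\log\alpha+i\beta\log(-1)$ is a linear form in two
logarithms with algebraic coefficients. It is non-zero by the
Gelfond--Schneider theorem. Baker's bound for the logarithm of such a form is
polynomial in the degree and in the logarithmic heights.

\medskip

Type~II was excluded in Proposition~\ref{pconj}, and $U\ne\pm1$ by
Proposition~\ref{pdist}. In view of Propositions~\ref{punit} and~\ref{pchar},
the box is either of type~III, or of type~I with $T=\{p\}$ and $p\le p_0$. In
both cases~$p$ is absolutely bounded and divides the level of~$C$. Also
$\bigl|\log|U|\bigr|\ge\log2$, because $|U|$ is a power of~$p$ different
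from~$1$. Proposition~\ref{pdist} then gives
\begin{equation}
\label{efar}
|Y_1-Y_2|\gtrsim1.
\end{equation}

Let~$x_1'$ be the vertex of~$C$ with $\deg(x_1,x_1')=p$, and put
$$
u_1=|u(x_1,\iota x_1)|,\qquad u_2=|u(x_1',\iota x_1')|.
$$
By Proposition~\ref{psmall}, these are algebraic numbers of degree and height
$\lesssim1$. By~(\ref{ecore}),
$$
y_{\kappa_1}(x_1)=Y_1,\quad y_{\kappa_2}(\iota x_1)=Y_2,\quad
y_{\kappa_1}(x_1')=Y_1/p,\quad y_{\kappa_2}(\iota x_1')=Y_2/p.
$$
All four numbers are $\gtrsim N^{1/2}$. So, with $\theta=\exp(-N^{1/3})$,
formula~(\ref{ephi}) gives
\begin{equation}
\label{esystem}
\begin{aligned}
\log u_1&=6\log(Y_2/Y_1)+2\pi(Y_1-Y_2)+O(\theta),\\
\log u_2&=6\log(Y_2/Y_1)+2\pi(Y_1-Y_2)/p+O(\theta).
\end{aligned}
\end{equation}

We first eliminate $Y_1-Y_2$. The positive number
$\rho=(u_2^p/u_1)^{1/(12(p-1))}$ satisfies $\rho=(Y_2/Y_1)^{1/2}(1+O(\theta))$.
Put
$$
\beta=(Y_1Y_2)^{1/2}\bigl(\rho^{-1}-\rho\bigr).
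$$
By~(\ref{eprod}) this is a real algebraic number of degree and height
$\lesssim1$, and
$$
\beta=Y_1-Y_2+O(N\theta).
$$
In particular $\beta\ne0$, by~(\ref{efar}).

Now we subtract the two equations~(\ref{esystem}) and obtain
$$
\log\frac{u_1}{u_2}-2\pi\left(1-\frac1p\right)\beta=O(N\theta).
$$
By Proposition~\ref{pbaker}, the left-hand side has absolute value at least
$\exp(-\tO(1))$. Hence $N^{1/3}\lesssim1$, which is false for large~$N$. This
contradiction proves Proposition~\ref{pmain}.\qed

\section{Rational Points and Galois Representations}
\label{sthm}

\paragraph{Proof of Theorems~\ref{tstar} and~\ref{tmain}}
It suffices to prove Theorem~\ref{tmain}. A non-trivial rational point of
$X_0(N)/W$ gives a box~$B$ of level~$N$ on which~$G_\Q$ acts through~$W$. We may
\textsl{shorten} any path~$B_\ell$ of length at least~$2$ by deleting both its
endpoints. The result is a box of level $N/\ell^2$.

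We first show that~$N$ has no prime factor $q>q_0$. If~$N$ is squarefree,
then~$W$ is a proper subgroup of $\WW(N)$. So~$B$ is of type~I, and
Proposition~\ref{pmain} applies.

Suppose that~$N$ is not squarefree and has such a factor~$q$. Choose a prime~$p$
with $p^2\mid N$, taking $p=q$ if possible. Shorten~$B_p$ to length
$k\in\{2,3\}$, and all the other paths to length~$0$ or~$1$. The new level
$p^kM$ is still divisible by~$q$. The new box is of type II or III, unless
$p^k=4$. In that case~$G_\Q$ fixes the midpoint of~$B_2$ and preserves a pair of
its neighbours, so it fixes the third neighbour. We replace~$B_2$ by the edge
joining these two fixed vertices. This gives a box of type~I and level~$2M$,
with $T=\{2\}$. In every case we contradict Proposition~\ref{pmain}.

Thus all prime factors of~$N$ are at most~$q_0$. For each prime $p\le q_0$,
apply Lemma~\ref{lnew} with~$D$ a large power of~$p$ and with $\ell\ne p$. We
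get a newform~$f$ of some level~$p^b$ such that $A_f(\Q)$ is finite. Here~$f$
and~$b$ depend on~$p$ only. If~$N$ is large, then $p^{b+1}\mid N$ for one of
these primes. By shortening we obtain a box $B'\subset B$ of level $N'=p^kM$,
where $k\in\{b+1,b+2\}$ and~$M$ is squarefree and prime to~$p$. There are only
finitely many possibilities for~$N'$, and the corners of~$B'$ define a rational
point of $X_0^*(N')$.

Let~$\phi$ be the composite map $X_0(N')\to X_0(p^b)\to A_f$. The sum
$\sum_{w\in\WW(N')}\phi\circ w$ factors through $X_0^*(N')$. It is not constant.
Indeed, at level~$N'$ the form $f|w_Q$ equals $\pm Q'f(Q'\tau)$, where
$Q'=Q/\gcd(Q,p^b)$~\cite{AL70}. Since $k>b$, we have $Q'>1$ for $Q>1$. So
$\sum_Qf|w_Q$ has first coefficient~$1$.

The rational points of $X_0^*(N')$ therefore lie in the fibres of an explicit
non-constant morphism above the finitely many rational torsion points of~$A_f$.
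Hence $\height(j_x)$ is effectively bounded when~$x$ is a corner of~$B'$. As~$x$
is also a vertex of~$B$, Corollary~\ref{cgr} bounds~$N$.\qed

\paragraph{Proof of Theorem~\ref{tq}}
Let $x\in\TT$ correspond to~$E$. Its Galois orbit is finite. For each~$\ell$,
let~$B_\ell$ be the centre of the finite subtree of~$\TT_\ell$ spanned by the
orbit of~$x_\ell$. It is a $G_\Q$-stable vertex or edge, and $B_\ell=\{x_\ell\}$
when $\ell\nmid d(E)$. These centres form a box of some squarefree level~$M$
prime to~$p$, as in~\cite{Elk04}.

The group~$G_\Q$ acts on the $p+1$ neighbours of~$x_p$ through~$\bar\rho_{E,p}$.
If the image lies in a Borel subgroup, one neighbour is fixed. Adding it
to~$B_p$ gives a box of type~I and level $pM$, with $T=\{p\}$. If the image lies
in the normalizer of a split Cartan subgroup, a pair of neighbours is stable.
For odd~$p$, adding this pair to~$B_p$ gives a box of type~II and level $p^2M$.
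In both cases $p\le q_0$ by Proposition~\ref{pmain}.\qed

\end{document}
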